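# The bifurcation locus of endomorphisms of $\mathbb P^k$ is not the closure of its interior

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dujardin asked whether the bifurcation locus in the space of degree $d$ endomorphisms of $\mathbb P^k$ is the closure of its interior. We show that the answer is no for all $k\ge2$ and $d\ge 2$. We also show that the supports of the first powers of the bifurcation current are pairwise distinct. A perturbation lemma, analogous to one used by Calegari, Koch and Walker for Bandt's conjecture, moves a piece of the postcritical set to any prescribed position. Aiming at a gap produces stable maps, and aiming at a trap produces robust bifurcations.

## 1. Introduction

Fix $k,d\ge2$, and let $\mathcal H$ be the space of holomorphic endomorphisms of $\mathbb P^k$ of algebraic degree $d$. For $f\in\mathcal H$, let $\mu_f$ be the equilibrium measure, $J^*(f)$ its support, and $L(f)$ the sum of its Lyapunov exponents. The function $L$ is continuous and plurisubharmonic [BB, DS].

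For a holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$, the *bifurcation current* is $T=dd^c_\lambda L(f_\lambda)$, and the *bifurcation locus* is $\mathrm{Bif}=\operatorname{supp}T$. The other parameters are *stable*. Berteloot, Bianchi and Dupont [BBD] proved that this agrees with the other natural notions of stability, such as holomorphic motion of the repelling cycles in $J^*$.

### Previous results

In dimension one, Bif is nowhere dense in every family [Ly, MSS]. Dujardin [D1] proved that Bif has non-empty interior in $\mathcal H$ for all $k,d\ge 2$. He raised the following problem at the end of [D1], and again in his ICM survey [D2, Question 2.10].

> Is the bifurcation locus in $\mathcal H$ the closure of its interior?

The strongest results so far point towards a positive answer.

- Taflin [Ta] proved that every bifurcating product of two degree $d$ polynomials lies in the closure of the interior of Bif.
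- Biebler [Bi] proved the same for Lattès maps of $\mathbb P^2$ of sufficiently large degree.
- Astorg and Bianchi [AB] studied polynomial skew products of $\mathbb C^2$ over a fixed base. They assume that the base is not conjugate to a power map or a Chebyshev polynomial, and that its Julia set is not totally disconnected. Then all powers of $T$, up to the dimension of the moduli space of the family, have the same support.
- Gauthier, Taflin and Vigny [GTV] proved that the support of the *bifurcation measure*, the top power of $T$ on the moduli space of $\mathcal H$, has non-empty interior.

### New results

Put $N=\binom{d+k-2}{k-1}$, so that $N\ge2$.

**Theorem A.** *For each $1\le q\le N$ there is an open set $\Omega_q\subset\mathcal H$ such that:*

1. *in every holomorphic family with values in $\Omega_q$, including $\Omega_q$ itself, the bifurcation locus is nowhere dense;*
2. *on $\Omega_q$ we have $T^q\neq0$ and $T^{q+1}=0$.*

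**Corollary B.** *For all $k,d\ge2$, the bifurcation locus in $\mathcal H$ is not the closure of its interior. Moreover,*
$$\operatorname{supp}T\supsetneq\operatorname{supp}T^2\supsetneq\dots\supsetneq\operatorname{supp}T^{N+1}.$$
*In particular, the support of the bifurcation measure is strictly smaller than the bifurcation locus.*

Indeed, $\mathrm{Bif}\cap\Omega_1$ is non-empty and nowhere dense, and $\Omega_q$ distinguishes the supports of $T^q$ and $T^{q+1}$. For $k=d=2$, one can take for $\Omega_1$ a small neighbourhood of the maps
$$(z,w)\mapsto\big(200(z-w/2)^2+10(w-1)+c,\ M(w^2-1)\big),\qquad |c|\le4,$$
where $M$ is fixed and large.

The same method gives a positive answer in another region.

**Theorem C.** *There is a connected open set $\Omega'\subset\mathcal H$, containing both stable and bifurcating maps, such that in every holomorphic family with values in $\Omega'$ the bifurcation locus is the closure of its interior.*

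### The method and related work

Bandt's conjecture is the analogous question for the connectedness locus of pairs of similarities. Calegari, Koch and Walker [CKW, §7] prove it in two steps. First, they find an open configuration of pieces of the limit set, called a *trap*, which forces an intersection. Second, their *surjective perturbation lemma* [CKW, Lemma 7.2.5 and Corollary 7.2.6] shows that an arbitrarily small change of parameter puts two deep pieces in any prescribed relative position.

We work in a region of $\mathcal H$ where the relevant part of the postcritical set consists of almost vertical graphs. Their positions move approximately under a semigroup of polynomials in one variable. Lemma 3.2 is a surjective perturbation lemma for these graphs. We use it with two targets.

- If the semigroup satisfies a Schottky-type separation condition, only boundedly many graphs survive in each generation. Sending them into a gap one at a time produces stable maps.
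- If the semigroup has a trap, sending one graph into it produces an open set of bifurcations.

Our traps are defined by a covering property instead of the planar crossing used in [CKW]. They are blenders in the sense of Bonatti and Díaz [BD]. Building them from a weakly repelling fixed point over a strongly expanding base is an idea of Dujardin [D1]. The vanishing of $T^{q+1}$ is modelled on the fact that, in dimension one, the current of a single critical point has zero self-intersection [DF].

**Notation.** Let $m=k-1$, and write points of $\mathbb C^k$ as $(z,w)\in\mathbb C\times\mathbb C^m$. We use the maximum norm on $\mathbb C^m$ and put
$$D_r=\{|z|<r\},\qquad \Delta=D_2^m,\qquad U=D_4\times\Delta,\qquad Z=\{\zeta\in\mathbb C^m:\zeta_1^d=\dots=\zeta_m^d=1\}.$$
We normalise $dd^c$ so that $dd^c\log|z|$ is the Dirac mass at $0$.

## 2. Postcritical graphs

Let $P(z,w)$ be a polynomial of degree $d$ with non-zero coefficient of $z^d$. For $\zeta\in Z$ put $p_\zeta=P(\cdot,\zeta)$. Call $P$ **admissible** if every $p_\zeta$ has simple critical points and satisfies
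$$p_\zeta^{-1}(\overline{D_5})\subset D_1.\tag{1}$$
By the Gauss–Lucas theorem, these critical points lie in $D_1$. For $M>0$, the map
$$f_{P,M}(z,w)=\big(P(z,w),\,M(w_1^d-1),\dots,M(w_m^d-1)\big)$$
extends to an element of $\mathcal H$, because its homogeneous part of degree $d$ vanishes only at $0$.

Let $\varepsilon>0$ be so small that the polydiscs $B_\zeta=\{|w-\zeta|<\varepsilon\}$ have disjoint closures contained in $\Delta$. Let $\Omega(P,\varepsilon)$ be the set of $f\in\mathcal H$ with the following properties.

- **(M1)** $f^{-1}(\overline U)\subset\bigcup_\zeta D_1\times B_\zeta$.
- **(M2)** For each $\zeta$ we have $f(\overline{D_4}\times\overline{B_\zeta})\subset\mathbb C^k$. For each $(z,w')\in\overline U$, there is exactly one $w\in\overline{B_\zeta}$ for which the last $m$ coordinates of $f(z,w)$ equal $w'$. This solution $w=b_\zeta(z,w')$ is non-degenerate and lies in $B_\zeta$.
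- **(M3)** Writing $f(z,b_\zeta(z,w'))=(a_\zeta(z,w'),w')$, we have $|a_\zeta(z,w')-p_\zeta(z)|<\varepsilon$ on $\overline U$.

By compactness and the implicit function theorem, $\Omega(P,\varepsilon)$ is open in $\mathcal H$, and $a_\zeta,b_\zeta$ are holomorphic in $(f,z,w')$. Furthermore,
$$f_{P',M}\in\Omega(P,\varepsilon)\quad\text{for all $P'$ close to $P$ and all large $M$,}\tag{2}$$
uniformly for $P$ in a compact set of admissible polynomials. Indeed, for $w'\in\overline\Delta$ the system $w_j^d=1+w_j'/M$ has one non-degenerate solution within $O(1/M)$ of each $\zeta\in Z$, and no others. For such a solution, $P'(\cdot,w)$ is a degree $d$ polynomial close to $p_\zeta$. This gives (M2) and (M3), and then (1) gives (M1).

For $f\in\Omega(P,\varepsilon)$, the charts $(z,w')\mapsto(z,b_\zeta(z,w'))$ have disjoint images covering $f^{-1}(U)$. In these charts $f$ takes the form
$$(z,w')\mapsto(a_\zeta(z,w'),w').\tag{3}$$

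A holomorphic function $\varphi:\Delta\to\mathbb C$ defines a **graph** $\Gamma_\varphi=\{z=\varphi(w)\}$, whose **position** is $\varphi(0)$. Given $\eta>0$, call the graph **flat** if $|\varphi-\varphi(0)|\le\eta$ on $\Delta$. Below, $f_*$ denotes push-forward of divisors by the proper map $f:f^{-1}(U)\to U$.

**Lemma 2.1.** *Let $\mathcal P$ be a compact set of admissible polynomials, and let $0<\delta\le1/10$. There is $\eta\in(0,\delta)$ such that the following holds for all small $\varepsilon$, all $P\in\mathcal P$ and all $f\in\Omega(P,\varepsilon)$.*

*(a) In $U$, the divisor $f_*[\operatorname{Crit}f]$ is a sum of $(d-1)d^m$ flat graphs, some of which may miss $U$. There is one for each pair $(\zeta,c)$ with $p_\zeta'(c)=0$, and its position is within $\delta$ of $p_\zeta(c)$.*

*(b) If $\varphi$ is flat and $|\varphi(0)|<2$, then $f_*[\Gamma_\varphi]=\sum_{\zeta\in Z}[\Gamma_{\varphi^\zeta}]$ in $U$, where the $\varphi^\zeta$ are flat and*
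$$|\varphi^\zeta-p_\zeta(\varphi(0))|<\delta\quad\text{on }\Delta.\tag{4}$$
*If $\varphi$ is flat and $|\varphi(0)|\ge2$, then $f_*[\Gamma_\varphi]=0$.*

*These graphs do not depend on the choice of $P$. Locally they depend holomorphically on $f$ and $\varphi$.*

*Proof.* Let $K\ge1$ bound all the $|p_\zeta'|$ on $D_4$, and put $\eta=\delta/(2K)$.

(a) By (M3), Cauchy's estimates and Rouché's theorem, $\partial_za_\zeta(\cdot,w')$ has exactly $d-1$ zeros in $D_2$. They are simple, and there is one, say $c(w')$, near each critical point $c$ of $p_\zeta$. By (3), the critical divisor in the chart is the sum of the graphs $z=c(w')$. Each is mapped biholomorphically onto the graph of $a_\zeta(c(w'),w')$. For small $\varepsilon$, this function is within $\eta/2$ of $p_\zeta(c)$.

(b) Suppose $|\varphi(0)|<2$, so that $|\varphi|<3$. By Rouché's theorem, the equation $z=\varphi(b_\zeta(z,w'))$ has a unique solution $z=\chi(w')$, and this solution is simple. Thus $\Gamma_\varphi$ is the graph of $\chi$ in the chart. It is mapped biholomorphically onto the graph of
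$$\varphi^\zeta(w')=a_\zeta(\chi(w'),w').$$
Since $|b_\zeta-\zeta|<\varepsilon$, Cauchy's estimates give $|\chi-\varphi(\zeta)|\le C\varepsilon$, where $C$ depends only on $k$. Hence, for small $\varepsilon$,
$$|\varphi^\zeta-p_\zeta(\varphi(\zeta))|\le(1+KC)\varepsilon\le\eta/2 .$$
So $\varphi^\zeta$ is flat. Also $|p_\zeta(\varphi(\zeta))-p_\zeta(\varphi(0))|\le K\eta=\delta/2$, which gives (4). The last assertion of (b) follows from (M1). ∎

We call the graphs in (a) the **critical graphs**, and the $\varphi^\zeta$ the **children** of $\varphi$. A graph with $|\varphi(0)|\ge2$ has no children.

**Standing setting.** Take $\mathcal P,\delta,\eta,\varepsilon$ as in Lemma 2.1, and put $\Omega=\bigcup_{P\in\mathcal P}\Omega(P,\varepsilon)$. Let $(f_\lambda)$ be a holomorphic family with values in $\Omega$, parametrised by a ball or polydisc $\Lambda$. Since $\Lambda$ is simply connected, we can index the critical graphs by $j=1,\dots,(d-1)d^m$ throughout $\Lambda$.

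A **label** $\gamma$ of generation $|\gamma|=n\ge1$ is an index $j$ followed by $n-1$ letters from $Z$. There are $(d-1)d^{mn}$ such labels. Taking successive children of the $j$-th critical graph gives a flat graph $\varphi_{\gamma,\lambda}$, which we call a **descendant** of $j$. It is defined for $\lambda$ in an open, possibly empty, set $\Lambda_\gamma$. Its position $h_\gamma(\lambda)$ is holomorphic on $\Lambda_\gamma$, and
$$\Lambda_j=\Lambda,\qquad\Lambda_{\gamma\zeta}=\{\lambda\in\Lambda_\gamma:|h_\gamma(\lambda)|<2\}.$$
By Lemma 2.1,
$$(f_\lambda^n)_*[\operatorname{Crit}f_\lambda]=\sum_{|\gamma|=n,\ \lambda\in\Lambda_\gamma}[\Gamma_{\varphi_{\gamma,\lambda}}]\quad\text{in }U.\tag{5}$$

We will often use the following fact:
$$F_\gamma=\{\lambda\in\Lambda_\gamma:|h_\gamma(\lambda)|\le4\}\ \text{ is closed in }\Lambda.\tag{6}$$
This is clear in generation one. By (1) and (4), $F_{\gamma\zeta}$ lies in $\{\lambda\in F_\gamma:|h_\gamma|\le1\}$. By induction the latter set is closed in $\Lambda$, and it is contained in $\Lambda_{\gamma\zeta}$. Thus (6) follows.

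Say that $j$ is **dead** at $\lambda$ if it has only finitely many descendants there. This is an open condition, with a locally uniform bound on the generations. Indeed, suppose $j$ has no descendant of generation $n$ at $\lambda$. By (6), at nearby parameters it has none of generation $n$ with position in $\overline{D_4}$, and hence none of generation $n+1$.

## 3. Surjective perturbation

Let $\sigma$ be a smooth probability measure with compact support in $D_3$, viewed as a $(1,1)$-form. Its potential $u_\sigma(t)=\int\log|z-t|\,d\sigma(z)$ is smooth and globally Lipschitz. By (6), each $h_\gamma^*\sigma$ extends by zero to a smooth closed semipositive form on $\Lambda$. Put
$$S_n=d^{-kn}\sum_{|\gamma|=n}h_\gamma^*\sigma .$$

**Proposition 3.1.** *There are smooth functions $L_n$ on $\Lambda$ such that $dd^cL_n=S_n$ and $L_n\to L$ locally uniformly. Consequently $S_n^{\,q}\to T^q$ for every $q\ge1$.*

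*Proof.* The last assertion follows from the first, because Monge–Ampère operators are continuous under locally uniform convergence [BT].

Choose a smooth probability measure $\tau$ with compact support in $\Delta$ that is invariant under $w\mapsto e^{i\theta}w$. Put
$$\nu=\sigma\otimes\tau,\qquad\nu_n=d^{-kn}(f_\lambda^n)^*\nu.$$
Then $\nu_n\to\mu_{f_\lambda}$ weakly [DS]. In particular $J^*(f_\lambda)\subset f_\lambda^{-1}(\overline U)\subset\mathbb C^k$. Hence
$$L(f_\lambda)=\int\log|R_\lambda|\,d\mu_{f_\lambda},$$
where $R_\lambda=\det Df_\lambda$ is computed in affine coordinates. This is a rational function whose degree is bounded in terms of $k$ and $d$. All constants below are locally uniform in $\lambda$.

*Step 1: a standard rate of convergence.* Let $\omega$ be the Fubini–Study form of mass one. Solving a Laplace equation, write $\nu_1-\nu=dd^c(v\,\omega^{k-1})$ with $v$ smooth and $|v|\le C$. If $\psi$ is smooth and $dd^c\psi\ge-\omega$, then
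$$\Big|\int\psi\,d(\nu_{n+1}-\nu_n)\Big|=d^{-kn}\Big|\int dd^c\psi\wedge(f_\lambda^n)^*(v\,\omega^{k-1})\Big|\le2Cd^{-n}.$$
Here we used that $dd^c\psi$ is a difference of two semipositive forms cohomologous to $\omega$. Summing gives $|\int\psi\,d(\nu_n-\mu_{f_\lambda})|\le4Cd^{-n}$.

By decreasing approximation, this bound holds for all $\omega$-plurisubharmonic $\psi$. The function $\log|R_\lambda|$ is a bounded multiple of a difference of two such functions. Therefore
$$L(f_\lambda)=\int\log|R_\lambda|\,d\nu_n+O(d^{-n}).\tag{7}$$

*Step 2: restriction to $w=0$.* For $y\in U$, put
$$\mathcal N_n(\lambda,y)=\prod_{f_\lambda^n(x)=y}R_\lambda(x),$$
counting multiplicities. This function is holomorphic on $\Lambda\times U$. The integral in (7) equals $d^{-kn}\int\log|\mathcal N_n|\,d\nu$. For fixed $\lambda$, the divisor of $\mathcal N_n$ is (5). Hence
$$\log|\mathcal N_n(\lambda,z,w)|=\sum_\gamma\log|z-\varphi_{\gamma,\lambda}(w)|+H(z,w),$$
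with $H$ pluriharmonic on $U$. Define
$$L_n(\lambda)=d^{-kn}\int\log|\mathcal N_n(\lambda,z,0)|\,d\sigma(z).$$
By the mean value property, $H$ contributes equally to $L_n$ and to the integral in (7). By flatness, the two contributions of a label differ by at most $d^{-kn}\eta\operatorname{Lip}(u_\sigma)$. There are $O(d^{(k-1)n})$ labels, so $L_n=L+O(d^{-n})$.

*Step 3: computing $dd^cL_n$.* Fix $\lambda_0$. Choose $r\in(3,4)$ different from all the $|h_\gamma(\lambda_0)|$ with $|\gamma|=n$. Let $I$ be the set of labels of generation $n$ that are defined at $\lambda_0$ and satisfy $|h_\gamma(\lambda_0)|<r$. By (5) and (6), for $\lambda$ near $\lambda_0$ and $z\in D_r$,
$$\mathcal N_n(\lambda,z,0)=e(\lambda,z)\prod_{\gamma\in I}(z-h_\gamma(\lambda)),$$
where $e$ is holomorphic and nowhere zero. So $L_n$ is the sum of $d^{-kn}\sum_{\gamma\in I}u_\sigma\circ h_\gamma$ and a pluriharmonic function. Since $dd^cu_\sigma=\sigma$, we get $dd^cL_n=S_n$. ∎

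The limit $T$ does not depend on $\sigma$. We can therefore prescribe the position of a postcritical graph.

**Lemma 3.2 (Surjective perturbation).** *Suppose that $\Lambda$ contains a bifurcation parameter, and let $W\subset D_3$ be open and non-empty. For all large $n$, there are a label $\gamma$ of generation $n$ and a connected component $X$ of $\Lambda_\gamma$ such that $h_\gamma(X)$ meets both $W$ and $\{|z|>4\}$.*

*Proof.* Take $\sigma$ supported in $W$, and a test form $\Psi$ with $\langle T,\Psi\rangle\ne0$. Call $\gamma$ *tame* if $F_\gamma=\Lambda$. For tame $\gamma$, the number
$$\langle h_\gamma^*\sigma,\Psi\rangle=\int(u_\sigma\circ h_\gamma)\,dd^c\Psi$$
is bounded independently of $\gamma$. So the tame labels contribute $O(d^{-n})$ to $\langle S_n,\Psi\rangle$.

By Proposition 3.1, for large $n$ there is therefore a non-tame label $\gamma$ of generation $n$ with $h_\gamma(\lambda)\in W$ for some $\lambda$. Let $X$ be the component of $\Lambda_\gamma$ containing $\lambda$. If $|h_\gamma|\le4$ on $X$, then $X$ is closed in $\Lambda$ by (6). Then $X=\Lambda$ and $\gamma$ is tame, a contradiction. ∎

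## 4. Aiming at a gap

Call an admissible polynomial $P$ **separated** if the sets $p_\zeta^{-1}(\overline{D_5})$, for $\zeta\in Z$, are pairwise disjoint.

**Proposition 4.1.** *Suppose that every $P\in\mathcal P$ is separated. In every holomorphic family with values in $\Omega$:*

*(a) the bifurcation locus is nowhere dense;*

*(b) $T^{q+1}=0$, provided each $P\in\mathcal P$ has at most $q$ pairs $(\zeta,c)$ with $p_\zeta'(c)=0$ and $|p_\zeta(c)|\le5$.*

*Proof.* Both statements are local, so we may use the standing setting. By (4) and separation, a flat graph has at most one child with position in $\overline{D_4}$. Induction gives the following.

> $(*)$ At each parameter, each index $j$ has at most one descendant of each generation with position in $\overline{D_4}$.

(a) Let $W=\{2<|z|<3\}$. Suppose that a descendant of $j$ of generation $n$ has position in $W$. By $(*)$, no descendant of $j$ of that generation has position in $D_2$. Hence $j$ is dead.

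Suppose that a ball $\Lambda$ consists of bifurcation parameters. Choose $\lambda_0\in\Lambda$ at which the set $I$ of dead indices has maximal cardinality. Shrink $\Lambda$ around $\lambda_0$ so that, for some $n_0$, no index in $I$ has a descendant of generation greater than $n_0$ anywhere on $\Lambda$.

Apply Lemma 3.2 to $W$ with $n>n_0$. We get a parameter $\lambda_1\in\Lambda$ and an index $j\notin I$ with a descendant whose position at $\lambda_1$ is in $W$. All indices in $I\cup\{j\}$ are dead at $\lambda_1$, contradicting maximality. So the closed set Bif has empty interior.

(b) By Lemma 2.1(a), at each parameter at most $q$ critical graphs have position in $\overline{D_4}$. By $(*)$, at most $q$ of the terms $h_\gamma^*\sigma$ of $S_n$ are non-zero there. Each term has square zero, so $S_n^{\,q+1}=0$. Now apply Proposition 3.1. ∎

**Remark.** There is a second way to deduce (a) from $(*)$. Only finitely many postcritical graphs have position in $W$, so the postcritical set is never dense in $\mathbb P^k$. By [BBD, Theorem 1.8], every non-empty open subset of Bif contains a map with dense postcritical set.

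## 5. Proof of Theorem A

Fix $1\le q\le N$. We construct a separated family in which exactly $q$ critical graphs move independently.

### The family

**Lemma 5.1.** *There are distinct points $\zeta^1,\dots,\zeta^q\in Z$ and polynomials $Q_0,\dots,Q_q$ in $w$, of degree at most $d$, with the following properties. For $1\le i,j\le q$, the value $Q_i(\zeta^j)$ is $1$ if $i=j$ and $0$ otherwise. The zeros of $Q_0$ in $Z$ are exactly $\zeta^1,\dots,\zeta^q$.*

*Proof.* List the $d$-th roots of unity as $\xi_0,\dots,\xi_{d-1}$. For $\alpha\in\{0,\dots,d-1\}^m$, put $|\alpha|=\sum\alpha_i$ and
$$\xi_\alpha=(\xi_{\alpha_1},\dots,\xi_{\alpha_m}),\qquad n_\alpha(w)=\prod_{i=1}^m\prod_{j<\alpha_i}(w_i-\xi_j).$$
Then $n_\alpha$ has degree $|\alpha|$, and $n_\alpha(\xi_\beta)\ne0$ exactly when $\alpha\le\beta$ coordinatewise.

The set $Y=\{\xi_\beta:|\beta|\le d-1\}$ has $N$ elements. By triangularity, every function on $Y$ is the restriction of a polynomial of degree at most $d-1$. Choose the $\zeta^j$ in $Y$, and obtain $Q_1,\dots,Q_q$ by interpolation.

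For every other $\zeta\in Z$, some polynomial of degree at most $d$ vanishes at all the $\zeta^j$ but not at $\zeta$. If $\zeta\in Y$, use interpolation. If $\zeta=\xi_\beta\notin Y$, use $n_\alpha$ with $\alpha\le\beta$ and $|\alpha|=d$. Let $Q_0$ be a generic linear combination of these polynomials, or $0$ if there is no other $\zeta$. ∎

The polynomial $A(z)=z^d+z^2$ has simple critical points, and exactly one of them has critical value $0$. Choose a linear form $\ell(w)$ that is injective on $Z$ and satisfies $|\ell|\le1/2$ there. For $c\in\overline{D_4}^{\,q}$, put
$$P_c(z,w)=t_2\,A\big(t_3(z-\ell(w))\big)+\kappa_c(w),\qquad\kappa_c=t_1Q_0+\sum_{j=1}^qc_jQ_j .$$
Write $p_{c,\zeta}=P_c(\cdot,\zeta)$. Its critical values are $t_2v+\kappa_c(\zeta)$, where $v$ runs over the critical values of $A$. Note that $\kappa_c(\zeta^j)=c_j$.

Choose the positive constants in the following order, uniformly in $c$.

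1. Take $t_1$ so large that $|\kappa_c(\zeta)|>5$ for all $\zeta\in Z\setminus\{\zeta^1,\dots,\zeta^q\}$.
2. Take $t_2$ so large that $|t_2v+\kappa_c(\zeta)|>5$ for all $\zeta\in Z$ and all critical values $v\ne0$.
3. The set $p_{c,\zeta}^{-1}(\overline{D_5})$ lies within $O(1/t_3)$ of $\ell(\zeta)$. Take $t_3$ so large that every $P_c$ is admissible and separated.

The only critical values in $\overline{D_5}$ are then $c_1,\dots,c_q$.

Apply Lemma 2.1 with $\mathcal P=\{P_c\}$ and $\delta=1/10$, and let $\Omega_q$ be the resulting open set $\Omega$. Proposition 4.1 gives part 1 of Theorem A, and also $T^{q+1}=0$.

### Non-vanishing of $T^q$

By (2), we can fix $M$ so that $f_{P_c,M}\in\Omega(P_c,\varepsilon)$ for all $c$. Consider this family over $\Lambda=D_4^q$. We show that
$$\int_\Lambda T^q=q!\,d^{-kq}.\tag{8}$$

Index the critical graphs so that $|h_j(c)-c_j|<\delta$ for $j\le q$. The other critical graphs have position outside $\overline{D_4}$ and contribute nothing. Hence $S_n=\sum_{j=1}^qS_{n,j}$, where $S_{n,j}$ collects the labels beginning with $j$. The closed form $S_{n,j}$ is supported in $\{|c_j|\le3+\delta\}$, and $S_{n,j}^2=0$ by $(*)$.

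Let $X$ be a disc on which $c_j$ ranges over $D_4$ and the other coordinates are fixed. Let $\gamma$ be a label beginning with $j$. By (6), the map
$$h_\gamma:\{c\in X\cap\Lambda_\gamma:|h_\gamma(c)|<3\}\to D_3$$
is proper. Let $e_\gamma$ be its degree, so that $\int_Xh_\gamma^*\sigma=e_\gamma$. Rouché's theorem gives $e_j=1$.

We claim that $e_{\gamma\zeta}=d\,e_\gamma$. Choose a regular value $r\in(1,2)$ of $|h_\gamma|$ on $X\cap\Lambda_\gamma$, and put $X_r=\{c\in X\cap\Lambda_\gamma:|h_\gamma(c)|<r\}$. This set is smoothly bounded and relatively compact in $X\cap\Lambda_{\gamma\zeta}$. By (1) and (4), it contains all the zeros of $h_{\gamma\zeta}$ in $X$.

By (1), we have $|p_{sc,\zeta}(h_\gamma(c))|>5$ for all $c\in\partial X_r$ and $s\in[0,1]$. Using (4) and this homotopy, the argument principle shows that $h_{\gamma\zeta}$ has as many zeros in $X_r$ as $p_{0,\zeta}\circ h_\gamma$. The polynomial $p_{0,\zeta}$ has $d$ zeros, all in $D_1$. This proves the claim.

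There are $d^{m(n-1)}$ labels of generation $n$ beginning with $j$, each of degree $d^{n-1}$. Thus
$$\int_XS_{n,j}=d^{-kn}\,d^{m(n-1)}\,d^{n-1}=d^{-k}.$$
By the Poincaré lemma with compact vertical supports [BoT, §6],
$$S_{n,j}=d^{-k}\,c_j^*\sigma+\mathrm d\beta_j,$$
where $\beta_j$ is a smooth $1$-form supported in $\{|c_j|\le r_0\}$ for some $r_0<4$. Stokes' theorem now gives
$$\int_\Lambda S_n^{\,q}=q!\int_\Lambda S_{n,1}\wedge\dots\wedge S_{n,q}=q!\,d^{-kq}.$$
The measures $S_n^{\,q}$ are all supported in the compact set $\overline{D_{3+\delta}}^{\,q}$. So Proposition 3.1 gives (8).

Finally, $c\mapsto f_{P_c,M}$ embeds $\Lambda$ in $\Omega_q$. Extend $c$ to local coordinates $(c,y)$ on $\mathcal H$, with $\Lambda=\{y=0\}$. If $T^q$ vanished on $\Omega_q$, slicing would give $(dd^cL(\cdot,y))^q=0$ for almost every $y$. Since $L$ is continuous, the same would hold for $y=0$, contradicting (8). This proves Theorem A and Corollary B. ∎

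**Remark.** The maps $f_{P_c,M}$ are regular polynomial skew products over a fixed base, and Proposition 4.1 applies to all families. So the conclusions of Theorem A also hold in the space of regular polynomial endomorphisms of $\mathbb C^k$. For $k=2$, they hold in the space of skew products over $w\mapsto M(w^d-1)$. Thus the hypothesis in [AB, Theorem 1.1] that the Julia set of the base is not totally disconnected cannot be dropped.

## 6. Aiming at a trap

A **trap** for an admissible polynomial $P$ consists of a round disc $V\Subset D_1$, a non-empty compact set $W\subset V$, and holomorphic maps $g_1,\dots,g_r$ defined near $\overline V$, such that:

- **(T1)** $g_j(\overline V)\subset V$, and $p_{\zeta^j}\circ g_j=\mathrm{id}$ for some $\zeta^j\in Z$;
- **(T2)** $W\subset\bigcup_jg_j(\operatorname{int}W)$;
- **(T3)** some iterate of $p_{\zeta^1}$ maps $V$ onto a set containing $\overline{D_1}$.

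We use the following result.

**Misiurewicz criterion** [BBD, Definition 1.5 and Theorem 1.6]. *Let $x(\lambda)\in J^*(f_\lambda)$ be a repelling periodic point depending holomorphically on $\lambda$, and let $n\ge1$. Suppose that $x(\lambda)\in f_\lambda^n(\operatorname{Crit}f_\lambda)$ holds at $\lambda_0$, but not for all $\lambda$ near $\lambda_0$. Then $\lambda_0\in\mathrm{Bif}$.*

The relation in the criterion is analytic in $\lambda$. So, over a connected parameter space, it suffices to check that it fails at one parameter.

**Proposition 6.1.** *Suppose that $P$ has a trap and that $\varepsilon$ is small. In every holomorphic family with values in $\Omega(P,\varepsilon)$, the bifurcation locus is the closure of its interior.*

*Proof.* We use the standing setting with $\mathcal P=\{P\}$. We take first $\delta$ and then $\varepsilon$ small in terms of $P$ and the trap.

*Step 1: inverse branches.* Choose $\rho>0$ such that, for each $j$, the closed discs of radius $\rho$ centred on $g_j(\overline V)$ lie in $V$, and $p_{\zeta^j}$ is injective on them. Let $(z',w')\in V\times\Delta$. By (M3) and Rouché's theorem, the equation $a_{\zeta^j}(z,w')=z'$ has exactly one solution with $|z-g_j(z')|<\rho$. Put
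$$G_j(z',w')=(z,b_{\zeta^j}(z,w')).$$
The $G_j$ are inverse branches of $f_\lambda$ and depend holomorphically on $\lambda$. They map $V\times\Delta$ into a fixed compact subset of itself, so they contract its Kobayashi metric uniformly.

For a sequence $s\in\{1,\dots,r\}^{\mathbb N}$, the limit
$$x_s(\lambda)=(z_s(\lambda),w_s(\lambda))=\lim_{n\to\infty}G_{s_1}\circ\dots\circ G_{s_n}(y)$$
is therefore uniform in $(s,\lambda,y)$ and independent of $y$. It is holomorphic in $\lambda$, and continuous in $s$ uniformly in $\lambda$. If $s$ is periodic, then $x_s(\lambda)$ is a repelling periodic point.

*Step 2: every $x_s(\lambda)$ lies in $J^*(f_\lambda)$.* Take a point $(z,w)\in J^*(f_\lambda)\subset D_1\times\Delta$. By (T3), $z$ has a preimage under a fixed iterate of $p_{\zeta^1}$ in a fixed compact subset of $V$. Apply (M3) and Rouché's theorem at each of these finitely many backward steps. For small $\varepsilon$, this gives an iterated preimage of $(z,w)$ in $V\times\Delta$. Since $J^*$ is closed and totally invariant, it contains all the $x_s(\lambda)$.

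*Step 3: every flat graph with position in $W$ contains some $x_s(\lambda)$.* By (T2), there is a compact set $W_0\subset\operatorname{int}W$ with $W\subset\bigcup_jg_j(W_0)$. Let $\varphi$ be flat, with $\varphi(0)=g_j(t)$ and $t\in W_0$. By (4), the child $\varphi^{\zeta^j}$ takes its values in $W$ if $\delta$ is small.

The function $\chi$ in the proof of Lemma 2.1 is within $\eta$ of $g_j(t)$. For small $\delta$, it is therefore within $\rho$ of $g_j\circ\varphi^{\zeta^j}$. Hence $G_j$ maps the graph of this child into $\Gamma_\varphi$.

The child again has position in $W$, so we can repeat the argument. This gives a sequence $s$ such that $\Gamma_\varphi$ meets $G_{s_1}\circ\dots\circ G_{s_n}(V\times\Delta)$ for every $n$. Thus $x_s(\lambda)\in\Gamma_\varphi$.

*Step 4: for a flat graph $\Gamma$ and fixed $\lambda$, the closed set $\{s:x_s(\lambda)\in\Gamma\}$ is nowhere dense.* Otherwise it contains all sequences with some given prefix. Taking the corresponding successive children of $\Gamma$ gives a flat graph containing every $x_s(\lambda)$. But the coordinates $z_s(\lambda)$ cover $W$, by Step 3 applied to constant graphs. This is impossible when $2\delta<\operatorname{diam}W$.

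*Step 5: conclusion.* Let $\Lambda$ be any ball containing a bifurcation parameter. Apply Lemma 3.2 to $\operatorname{int}W$, obtaining $n$, $\gamma$ and $X$. It suffices to show that the non-empty open set
$$X'=\{\lambda\in X:h_\gamma(\lambda)\in\operatorname{int}W\}$$
is contained in Bif.

Fix $\lambda_1\in X'$. Consider the holomorphic functions
$$\Phi_s(\lambda)=z_s(\lambda)-\varphi_{\gamma,\lambda}(w_s(\lambda)),\qquad\lambda\in X.$$
By Step 3, some $\Phi_s$ vanishes at $\lambda_1$. It does not vanish where $|h_\gamma|>4$, so it is not identically zero on the connected set $X$.

By (5) and Step 4, there are periodic sequences $s'\to s$ with $x_{s'}(\lambda_1)\notin f_{\lambda_1}^n(\operatorname{Crit}f_{\lambda_1})$. By Hurwitz's theorem, the functions $\Phi_{s'}$ have zeros tending to $\lambda_1$. These zeros lie in Bif by the Misiurewicz criterion. Hence $\lambda_1\in\mathrm{Bif}$. ∎

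### Proof of Theorem C

We use standard facts about polynomials in one variable [MSS, Mi]. For $t$ near $i=\sqrt{-1}$, let
$$u_t(z)=tz+10z^d.$$
Then $|u_t(z)|\ge8|z|$ for $|z|\ge1$. The critical points of $u_t$ are simple. They are permuted transitively by multiplication by the $(d-1)$-th roots of unity, which commutes with $u_t$. Let $c_t$ be one of them, chosen holomorphically in $t$.

*Choice of parameters.* At $t=i$ the fixed point $0$ is non-persistently indifferent, so the family $t\mapsto u_t^n(c_t)$ is not normal there. Apply Montel's theorem to $0$, a non-zero preimage of $0$, and $\infty$. This gives $t_0$ arbitrarily close to $i$ and $n\ge1$ such that $u_t^n(c_t)$ has an isolated zero at $t_0$.

The polynomial $u_{t_0}$ is postcritically finite, so its fixed point $0$ is repelling; that is, $|t_0|>1$. Let $E\subset\{|t|>1\}$ be a small closed disc centred at $t_0$, with $u_t^n(c_t)\ne0$ on $\partial E$. The critical orbit is not normal at $t_0$. So there is $t_1\in\operatorname{int}E$ for which all critical orbits of $u_{t_1}$ escape to infinity.

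Put $P_t(z,w)=u_t(z)-\kappa w_1$, with $\kappa>0$ small. These polynomials are admissible.

*Each $P_t$ with $t\in E$ has a trap.* Use the coordinate $x=z/\kappa$. As $\kappa\to0$, the inverse branch of $P_t(\cdot,\zeta)$ near $0$ converges to $x\mapsto(x+\zeta_1)/t$, locally uniformly in $x$ and uniformly in $t\in E$.

Take $\zeta^1=(1,\dots,1)$, and take $\zeta^2\in Z$ with a different first coordinate. After an affine change of $x$, the two limit maps are $x\mapsto x/t\pm1$. In this coordinate, let
$$W=\{|\operatorname{Re}x|\le3/2,\ |\operatorname{Im}x|\le6/5\}.$$
For $t=i$, the two images of $\operatorname{int}W$ have union
$$\{|\operatorname{Re}x|<11/5,\ |\operatorname{Im}x|<3/2\},$$
which contains $W$. Since $|t|>1$ on $E$, both maps send a sufficiently large closed disc $\overline V$ into its interior. So (T1) and (T2) hold, provided $E$ is close to $i$ and $\kappa$ is small.

The disc $V$ contains a repelling fixed point of $P_t(\cdot,\zeta^1)$ with multiplier close to $i$. This polynomial is therefore not conjugate to $z^d$, and so it has no finite exceptional point. Hence the increasing forward images of $V$ exhaust $\mathbb C$, which gives (T3).

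*The set $\Omega'$.* By (2) and compactness, finitely many of the open sets given by Proposition 6.1 contain all the maps $f_t=f_{P_t,M}$ with $t\in E$ and $M$ large. Fix a sufficiently large $M$. Let $\Omega'$ be the component of the union of these open sets that contains the $f_t$. The conclusion of Proposition 6.1 is local, so it holds in $\Omega'$.

*It contains a stable map.* The critical orbits of $u_{t_1}$ escape. If $\kappa$ is small and $M$ is large, Lemma 2.1 applied with small $\delta$ shows that every index is dead at $f_{t_1}$. So $S_l=0$ on a fixed neighbourhood of $f_{t_1}$ in $\mathcal H$ for all large $l$. By Proposition 3.1, $f_{t_1}$ is stable.

*It contains a bifurcating map.* The base map has a fixed point $w^*$ within $O(1/M)$ of $\zeta^1$. On the invariant line $\{w=w^*\}$, the map $f_t$ is the polynomial $v_t=u_t-\kappa w_1^*$. This polynomial has a unique fixed point $y(t)$ near $0$, and $y(t)=O(\kappa)$.

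The branch $G_1$ preserves this line, so $(y(t),w^*)$ is its fixed point. By Steps 1 and 2 above, this point is repelling and lies in $J^*(f_t)$.

For small $\kappa$, Rouché's theorem gives $t_2\in\operatorname{int}E$ with $v_{t_2}^n(c_{t_2})=y(t_2)$. Thus $(y(t),w^*)\in f_t^n(\operatorname{Crit}f_t)$ at $t=t_2$. This relation fails at $t_1$, because all indices are dead there. By the Misiurewicz criterion, $f_{t_2}\in\mathrm{Bif}$. ∎

We do not decide whether the support of the bifurcation measure is itself the closure of its interior.

## References

[AB] M. Astorg and F. Bianchi, *Higher bifurcations for polynomial skew products*, J. Mod. Dyn. 18 (2022), 69–99.

[BB] G. Bassanelli and F. Berteloot, *Bifurcation currents in holomorphic dynamics on $\mathbb P^k$*, J. Reine Angew. Math. (2007), 201–235.

[BT] E. Bedford and B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976).

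[BBD] F. Berteloot, F. Bianchi and C. Dupont, *Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\mathbb P^k$*, Ann. Sci. Éc. Norm. Supér. 51 (2018); arXiv:1403.7603.

[Bi] S. Biebler, *Lattès maps and the interior of the bifurcation locus*, J. Mod. Dyn. 15 (2019), 95–130.

[BD] C. Bonatti and L. J. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[BoT] R. Bott and L. W. Tu, *Differential Forms in Algebraic Topology*, Springer, 1982.

[CKW] D. Calegari, S. Koch and A. Walker, *Roots, Schottky semigroups, and a proof of Bandt's conjecture*, Ergodic Theory Dynam. Systems 37 (2017), 2487–2555.

[DS] T.-C. Dinh and N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*, in Lecture Notes in Math. 1998, Springer, 2010.

[D1] R. Dujardin, *Non-density of stability for holomorphic mappings on $\mathbb P^k$*, J. Éc. polytech. Math. 4 (2017); arXiv:1610.01785.

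[D2] R. Dujardin, *Geometric methods in holomorphic dynamics*, Proceedings of the ICM 2022; arXiv:2109.04185.

[DF] R. Dujardin and C. Favre, *Distribution of rational maps with a preperiodic critical point*, Amer. J. Math. 130 (2008).

[GTV] T. Gauthier, J. Taflin and G. Vigny, *Sparsity of postcritically finite maps of $\mathbb P^k$ and beyond: a complex analytic approach*, arXiv:2305.02246.

[Ly] M. Lyubich, *Some typical properties of the dynamics of rational mappings*, Russian Math. Surveys 38 (1983).

[MSS] R. Mañé, P. Sad and D. Sullivan, *On the dynamics of rational maps*, Ann. Sci. Éc. Norm. Supér. 16 (1983).

[Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.

[Ta] J. Taflin, *Blenders near polynomial product maps of $\mathbb C^2$*, J. Eur. Math. Soc. 23 (2021); arXiv:1702.02115.
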